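# Monodromy and weights on nearby cycles with coefficients in mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gabber proved that in equal characteristic the monodromy filtration on the nearby cycles of a pure perverse sheaf is the weight filtration. Over a $p$-adic field, Hansen and Zavyalov obtained this for constant coefficients on a smooth generic fibre with local coordinates. We prove it, on arbitrary integral models, for direct images under projective morphisms whose defect of semismallness is at most one, and for local systems coming from abelian schemes. In particular it holds for the intersection complex of every threefold.

## 1. Notation and statement of the theorem

Let $K$ be a finite extension of $\mathbb Q_p$ with ring of integers $\mathcal O$, let $k$ be an algebraic closure of its residue field, and let $\ell\neq p$. Let $\mathcal Y$ be an $\mathcal O$-scheme of finite type with generic fibre $Y$.

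If $\mathcal F$ is a perverse $\overline{\mathbb Q}_\ell$-sheaf on $Y$, its nearby cycles $\Psi\mathcal F$ form a perverse sheaf on $\mathcal Y_k$ with a Galois action. The logarithm of inertia $N:\Psi\mathcal F\to\Psi\mathcal F(-1)$ defines the increasing monodromy filtration $M$, and a lift of Frobenius allows us to speak of weights. We call $\Psi\mathcal F$ *monodromy-pure of weight $w$* if $\mathrm{gr}^M_a\Psi\mathcal F$ is pure of weight $w+a$ for every $a$. We use the same term for Galois representations.

This property is expected whenever $\mathcal F$ is pure of geometric origin. For $\mathcal Y=\operatorname{Spec}\mathcal O$ it is Deligne's weight-monodromy conjecture, known for surfaces [RZ, dJ] and for complete intersections in toric varieties [Sc]. Fargues [F] showed that the filtered stalks of $\Psi\mathcal F$ are invariants of the formal germ. Boyer [Bo] used this to compute them for the Lubin–Tate tower. For general models one has the following.

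**Theorem 1.1** (Gabber [BB, 5.1.2]; Hansen–Zavyalov [HZ, 4.4.4]). *Over a curve over a finite field, nearby cycles of pure perverse sheaves are monodromy-pure. Over $\mathcal O$, the nearby cycles of the constant sheaf are monodromy-pure if, étale locally on the formal model, the rigid generic fibre is étale over a closed polydisc.*

We treat non-constant coefficients and singular generic fibres. Chow groups have rational coefficients throughout.

**Theorem 1.2.** *Let $f:X\to Y$ be projective, with $X$ smooth over $K$ of pure dimension $d$. Assume one of the following.*

*(a) $\dim (X\times_YX)\le d+1$.*

*(b) There are a relatively ample class $L$ and a cycle $\Lambda\in CH_{d+1}(X\times_YX)$ such that the relative correspondences $L,[L,\Lambda],\Lambda$ satisfy the relations of $\mathfrak{sl}_2$.*

*Then $\Psi\big({}^p\mathcal H^j(Rf_*\overline{\mathbb Q}_\ell[d])\big)$ is monodromy-pure of weight $d+j$ for every $j$.*

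Nothing is assumed about the model $\mathcal Y$ or about $p$.

**Corollary 1.3.** *The sheaf $\Psi\mathcal F$ is monodromy-pure in the following cases.*

1. *$\mathcal F=\mathrm{IC}_Y$, where $Y$ is a variety of dimension at most $3$, or a variety with a projective semismall resolution. For an arbitrary variety $Y$, the conclusion holds outside the closure in $\mathcal Y$ of a closed subset of $Y$ of codimension at least $4$.*
2. *$\mathcal F$ is a perverse direct image of the constant sheaf under a projective morphism with smooth source and fibres of dimension at most $1$.*
3. *$Y$ is smooth and $\mathcal F[-\dim Y]$ is a direct summand of a tensor power of the $R^1$ of a projective abelian scheme over $Y$.*

The proof does not use perfectoid spaces. M. Saito [Sa] showed that the standard conjectures on the special fibre would imply the weight-monodromy conjecture. In §2 we establish a substitute for them, a non-strict Hodge index inequality over $k$. In §§3–4 it yields real cohomology groups for varieties in characteristic zero, satisfying the Hodge–Riemann relations. A failure of purity leaves a trace in these groups, and §5 excludes that trace by an argument on supports. A generic Kummer twist then gives the local statement (§6).

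We do not prove the global weight-monodromy conjecture, nor the analogue of Theorem 1.2 for general families of surfaces. Since the inequality of §2 is not strict, our real groups might be larger than their $\ell$-adic counterparts. Hypothesis (a) or (b) is what controls the difference.

## 2. A Hodge index inequality over $k$

In this section varieties are smooth and projective over $k$. We write $H(X)$ for $\mathbb Q_\ell$-cohomology and trivialize Tate twists. Algebraic classes are $\mathbb Q$-combinations of cycle classes. A product of polarized varieties carries the sum of the polarizations.

Let $Z\subset X$ be a smooth complete intersection of very ample divisors. Restriction to $Z$ is injective in degrees $\le\dim Z$, and the Gysin map is injective in degrees $>\dim Z$. Together with hard Lefschetz [D] on $Z$, this shows:

$$\text{a product of } j \text{ ample classes is injective on } H^{\dim X-j}(X).\tag{1}$$

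### 2.1. Admissible classes

The following is a variant of André's motivated cycles [An].

**Definition 2.1.** A *unit* is an algebraic class $\delta$ on a connected polarized variety $(B,L)$ of dimension $g$, of the form $\delta=L^e\delta'$ with $\delta'\in H^{g-e}(B)$ primitive and $\int\delta\delta'\in\mathbb Q^\times$. A class $\alpha\in H(X)$ is *admissible* if $\alpha\otimes\delta$ is algebraic for some unit $\delta$.

Tensor products of units are units. So admissible classes include the algebraic ones and are stable under sums, products, pullback and pushforward. We may therefore speak of admissible linear maps. Let $R\subset\mathbb Q_\ell$ be the ring of admissible classes on a point.

**Lemma 2.2.** *The inverses of the hard Lefschetz isomorphisms and the projectors of the primitive decomposition are admissible.*

*Proof.* Let $X$ be connected of dimension $n$. Its Künneth projectors are algebraic [KM]. Let $V$ be the sum of the $H^i(X)$ with $i\le n$ of a given parity, let $V'$ be the sum of the corresponding $H^{2n-i}(X)$, and put $b=\dim V$. The isomorphism $\omega=\bigoplus L^{n-i}:V\to V'$ is an algebraic element of $V'\otimes V'$. Antisymmetrization is a combination of permutations of factors, so
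$$\delta=\textstyle\bigwedge^b\omega\in\det V'\otimes\det V'\subset H(X^{2b})$$
is algebraic. As $L$ preserves $V'$ and is nilpotent, $L\delta=0$. Thus $\delta=L^e\delta'$ with $\delta'$ primitive.

The Weyl element $s\in SL_2(\mathbb Q)$ acts on cohomology compatibly with products, and $s\delta\in\mathbb Q^\times\delta'$. The endomorphism $s\omega$ of $V$ has its eigenvalues in $\mathbb Q^\times$. Let $v\in\det V$ and $v^*\in\det V'$ be dual generators, and write $\omega v=cv^*$. Up to factors in $\mathbb Q^\times$ we have $\delta=c\,v^*\otimes v^*$ and $sv^*=c^{-1}v$. Hence $\int\delta\delta'\in\mathbb Q^\times$, and $\delta$ is a unit.

The natural map $\bigwedge^{b-1}V'\to V\otimes\det V'$ is algebraic. By Cramer's rule, its tensor square sends $\bigwedge^{b-1}\omega$ to a nonzero rational multiple of $\omega^{-1}\otimes\delta$. So $\omega^{-1}$ is admissible. The primitive projectors are polynomials in $L$, these inverses and the Künneth projectors. ∎

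### 2.2. The inequality

The idea of applying hard Lefschetz to projective bundles comes from Bloch and Gieseker [BG].

**Lemma 2.3.** *Let $A$ be an ample class and $D$ a divisor class on a variety $Z$ of dimension $n$. Suppose that $0\ne v\in H^{n-1}(Z)\otimes\overline{\mathbb Q}_\ell$ satisfies $A^2v=0$ and $Dv=xAv$. Then $x^2$ is not a negative rational number.*

*Proof.* Suppose it is. Choose ample line bundles $B_\pm$ with classes $aA\pm bD$, $b\neq0$. Then $B_+v=\beta Av$ and $B_-v=\bar\beta Av$, where $\beta\ne\bar\beta$ are conjugate in an imaginary quadratic field. Put
$$t_m=\frac{\beta^{m+1}-\bar\beta^{m+1}}{\beta-\bar\beta}\in\mathbb Q.$$

On $Z^m$, write again $A,B_\pm$ for the sums of the pullbacks. A monomial of degree $m+1$ in these classes kills $v^{\otimes m}$. A homogeneous polynomial $P(A,B_+,B_-)$ of degree $m$ sends it to $m!\,P(1,\beta,\bar\beta)(Av)^{\otimes m}$.

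Let $\eta$ be the ample tautological class on $\mathbb P(B_+\oplus B_-)\to Z^m$. From $(\eta-B_+)(\eta-B_-)=0$ we get
$$\eta^m(\eta+sA)\,v^{\otimes m}=m!\,(t_m+st_{m-1})\,\eta\,(Av)^{\otimes m}.$$
By (1), this is nonzero for every rational $s\ge0$. Since $t_0=1$, induction gives $t_m>0$ for all $m$. But $t_m=|\beta|^m\sin((m+1)\theta)/\sin\theta$ with $0<\theta<\pi$, a contradiction. ∎

**Theorem 2.4.** *There is a ring homomorphism $\varphi:R\to\mathbb R$ such that*
$$\varphi\Big((-1)^a\int_X L^{n-2a}\alpha^2\Big)\ge0$$
*for every polarized variety $(X,L)$ of dimension $n$ and every primitive admissible $\alpha\in H^{2a}(X)$.*

*Proof. Step 1: a preordering.* For connected $X$ put
$$\nu(\alpha)=(-1)^a\frac{n!}{(n-2a)!}\cdot\frac{\int L^{n-2a}\alpha^2}{\int L^n},$$
and let $\Sigma\subset R$ be the set of these numbers. It contains the squares, and $\nu(\alpha_1\otimes\alpha_2)=\nu(\alpha_1)\nu(\alpha_2)$. If $\alpha_1,\alpha_2$ have the same positive degree, then $\nu(\alpha_1\otimes1+1\otimes\alpha_2)=\nu(\alpha_1)+\nu(\alpha_2)$.

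The difference $w_0$ of the two rulings of $\mathbb P^1\times\mathbb P^1$ has $\nu=2$, so $(w_0\otimes1+1\otimes w_0)/2$ has $\nu=1$. Tensoring with it raises degrees without changing $\nu$. Hence $\Sigma$ is closed under sums and products, and each of its elements comes from a class with $a>0$.

*Step 2: a construction.* Let $\alpha\neq0$, $a>0$ and $\nu=\nu(\alpha)$. Replace $X$ by a complete intersection of dimension $2a$. Then $L\alpha=0$, and $(-1)^a\int\alpha^2$ is a positive rational multiple of $\nu$. Choose a unit $\delta=L^e\delta'$ on $B$, of dimension $g$, with $\alpha\otimes\delta$ algebraic. Let $w=w_0^{\otimes a}$ on $T=(\mathbb P^1\times\mathbb P^1)^a$. On $X'=X\times B\times T\times B$ put
$$\gamma=\alpha\otimes\delta\otimes w\otimes\delta,\qquad y_1=\alpha\otimes1\otimes1\otimes\delta',\qquad y_2=1\otimes\delta'\otimes w\otimes1 .$$
The class $\gamma$ is algebraic of codimension $j=2a+g+e$. The $y_i$ are independent, admissible and primitive, of degree $\dim X'-j$. Expanding gives
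$$\gamma y_1=b_1\nu L^jy_2,\qquad \gamma y_2=b_2L^jy_1,\qquad b_i\in\mathbb Q,\quad b_1b_2>0.\tag{2}$$
In particular, every monomial in $L,\gamma$ of codimension $>j$ kills the $y_i$.

Write a nonzero multiple $m\gamma$ as $\mathrm{ch}(E_1)-\mathrm{ch}(E_2)$ for vector bundles $E_i$. For large $t$, let $E$ be the sum of $E_1(t)$ and the kernel of a surjection $\mathcal O_{X'}^{\,r}\to E_2(t)$. Then $\mathrm{ch}(E)=r+m\gamma e^{tL}$. So the Chern classes of $E$ lie in $\mathbb Q[L,\gamma]$, they vanish in codimensions strictly between $0$ and $j$, and $c_j(E)\in\mathbb Q^\times\gamma$.

On $W=\mathbb P(E)$, with tautological class $\xi$, take an ample class $A=L+\tau\xi$ with $\tau\in\mathbb Q_{>0}$. Put $J=j+r-1$. Reduce modulo the relation satisfied by $\xi$. For $y$ in the span of $y_1,y_2$, we find that polynomials of degree $J+1$ in $L,\xi$ kill $y$, and that
$$LA^{J-1}y=c_1\xi^{r-1}L^jy,\qquad A^Jy=\xi^{r-1}(c_2L^j+c_3\gamma)y,\qquad c_i\in\mathbb Q^\times.\tag{3}$$

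*Step 3: $-1\notin\Sigma$.* Suppose $\nu=-1$. By (2) there is $y\neq0$ in the $\overline{\mathbb Q}_\ell$-span of the $y_i$ with $\gamma y=xL^jy$ and $x^2=-b_1b_2$. Let $Z\subset W$ be a smooth intersection of $J-1$ very ample divisors proportional to $A$, and let $v=y|_Z$. Then $v\neq0$ has degree $\dim Z-1$. By (3) and injectivity of the Gysin map,
$$A^2v=0,\qquad Lv=c_1(c_2+c_3x)^{-1}Av.$$
Some rational combination $D$ of $L$ and $A$ therefore satisfies $Dv=xAv$. This contradicts Lemma 2.3.

So $\Sigma$ is a proper preordering. There is thus a homomorphism $\varphi_0$ from $R$ to a real closed field with $\varphi_0(\Sigma)\ge0$ [BCR, §4.3].

*Step 4: boundedness.* For $t\in\mathbb Q$, the class $y=y_1+ty_2$ is admissible and $A$-primitive on $W$. By (2) and (3),
$$\int_WA^Jy^2=(a_1+a_3t)\nu+a_2t^2,\qquad a_i\in\mathbb Q,\quad a_3\neq0.$$
After multiplication by a sign independent of $t$, its image under $\varphi_0$ is nonnegative. A suitable $t$ therefore bounds $\varphi_0(\nu)$ above by a rational number. This applies to all squares in $R$, so every element of $\varphi_0(R)$ is bounded by an integer. Take $\varphi$ to be the standard part of $\varphi_0$. ∎

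### 2.3. The real spaces $M_U$

Fix $\varphi$. Consider a finite-dimensional graded real space $M$, concentrated in degrees of one parity, with perfect symmetric pairings $M^m\times M^{2n-m}\to\mathbb R$. Fix signs with $\sigma(m+2)=-\sigma(m)$. A self-adjoint operator $L$ of degree $2$ *polarizes* $M$ if $L^j:M^{n-j}\to M^{n+j}$ is bijective for all $j\geq 0$, and
$$\sigma(n-j)\langle x,L^jx\rangle>0\quad\text{for }0\ne x\in M^{n-j}\text{ with }L^{j+1}x=0.$$

Let $U$ be a primitive cohomology group, of degree $u$, of some polarized variety, with its Lefschetz form. Take the admissible elements of $H^m(X)\otimes U$, extend scalars by $\varphi$, and divide by the kernel of the intersection pairing. Call the result $M_U^m(X)$.

This space is finite-dimensional, because Gram determinants of size greater than $\dim (H^m(X)\otimes U)$ vanish. It defines an additive functor on Chow motives over $k$. By Lemma 2.2 and Theorem 2.4, every ample class polarizes $M_U(X)$, with $\sigma(m)=(-1)^{(m+u)/2}$. Indeed, a semidefinite nondegenerate form is definite.

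**Lemma 2.5.** *Let $e$ be an endomorphism of a bounded complex $C$ of Chow motives over $k$. If $e$ is zero on $H^0(M_U^m(C))$ for every $U$, then $1-e$ is invertible on $H^0(H^m(C))$.*

*Proof.* By Lemma 2.2, each $V^i=H^m(C^i)$ is an admissible direct summand of a finite sum of spaces $U$. Let $\mathcal E$ be the algebra of admissible endomorphisms of $\bigoplus V^i$, with scalars extended by $\varphi$, modulo the kernel of the trace form.

For a sum of spaces $U$ the corresponding algebra is semisimple. Indeed, by Theorem 2.4 every nonzero $f:U\to U'$ in it has $\operatorname{Tr}(f^*f)\neq0$, where $f^*$ is the adjoint. Applying this repeatedly shows that $f^*f$ is not nilpotent, so $f$ is not in the radical. The algebra $\mathcal E$ is a corner of such an algebra, and is semisimple too.

In $\mathcal E$ we can therefore write $1_{V^0}=q+dh+h'd$ with $dq=0$. The hypothesis says that the cocycle $eq$ is a boundary. Hence $e=dh_1+h_2d$ on $V^0$, for some $h_1,h_2\in\mathcal E$.

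Approximate $h_1,h_2$ by actual admissible maps. We obtain an admissible endomorphism $e'$ of $V^0$ that induces $e$ on cohomology and is as small as we like in $\mathcal E$. Now $\det(1-e')$ is a universal polynomial in the traces of the powers of $e'$. Its image under $\varphi$ is close to $1$, so it is nonzero. ∎

## 3. Real cohomology of the generic fibre

Let $F$ be the completion of the maximal unramified extension of $K$. In §§3–4, varieties are smooth, projective and equidimensional over $F$, unless called subvarieties.

**Definition 3.1.** A *theory* is an additive functor $A$ from Chow motives over $F$ to finite-dimensional graded real spaces concentrated in one parity, under which the Lefschetz motive shifts degrees by $2$. It comes with signs $\sigma(m)$ and perfect symmetric pairings $A^m(X)\times A^{2\dim X-m}(X)\to\mathbb R$ for which transposed correspondences are adjoint. It is *polarized* (in dimension $\le n$) if every ample class on every $X$ (of dimension $\le n$) polarizes $A(X)$.

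We use constructible rational motives, with their six operations, duality, absolute purity and $\ell$-adic realization [CD1, CD2]. Write $\mathfrak h(X)$ for the cohomological motive of $X$. Let $i,j$ be the inclusions of the closed and generic points of $\operatorname{Spec}\mathcal O_F$. The functor $T=i^*j_*$ from motives over $F$ to motives over $k$ is exact and lax monoidal. The weight complex functor $t$, from motives over $k$ to complexes of Chow motives up to homotopy, is exact [Bon] and symmetric monoidal [Ao]. Put
$$I_U^m(X)=H^0\big(M_U^m(tT\mathfrak h(X))\big).$$

A uniformizer gives a splitting $T\mathbf 1=\mathbf 1\oplus\mathbf 1(-1)[-1]$. Cup product, the trace of $X$ and projection to $\mathbf 1$ define a symmetric pairing on $I_U(X)$. Transposed correspondences are adjoint for it, since they are adjoint on Chow motives.

**Proposition 3.2.** *$I_U$ is a theory, and $I_U^m(X)=0$ for $m<0$. Let $h$ be the pullback of the hyperplane class by a morphism $X\to\mathbb P^N$. There is an alteration $\widetilde X\to X$ with an ample class $L$ such that $L+sh$ polarizes $I_U(\widetilde X)$ for every rational $s\ge0$.*

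*Proof.* Suppose first that $X$, of dimension $n$, has a projective strictly semistable model $\mathcal X$ over a finite extension $F'$ of $F$. Let $X_s$ be its special fibre, and $X^{(q)}$ the disjoint union of the $(q+1)$-fold intersections of its components. Let $\rho$ and $\rho'$ be the alternating sums of restriction maps and of Gysin maps.

By localization and absolute purity, $T\mathfrak h(X)$ is the cone of a morphism
$$\mathfrak h(X_s)^\vee(-n-1)[-2n-2]\longrightarrow\mathfrak h(X_s).$$
The weight complex of the target is the Čech complex of the $\mathfrak h(X^{(q)})$, and that of the source is its twisted dual. The only component of the morphism between them is pushforward from $X^{(0)}$ to $\mathcal X$ followed by restriction. It equals $\pm\rho'\rho$ because $X_s$ is principal. Thus
$$I_U(X)=\ker\rho/\operatorname{im}\rho'\rho,\quad\text{computed in }M_U(X^{(0)}).$$
The trace restricts on $\mathfrak h(X_s)$ to an element of $CH_n(X_s)$. Its $\ell$-adic realization shows that this element is $[F':F]\,[X_s]$. So the pairing is a positive multiple of the intersection pairing of $X^{(0)}$.

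We now follow the method used for Chow groups in [BGS] and [K2]. Form the Steenbrink complex
$$S_a=\bigoplus_{q\ge|a|,\ q\equiv a\ (2)}M_U(X^{(q)}),$$
with its usual shifts. Its differential $d:S_a\to S_{a-1}$ is $\rho+\rho'$ up to signs, and $N:S_a\to S_{a-2}$ is the identity on common summands. A class $L$ ample on $\mathcal X$ polarizes every $M_U(X^{(q)})$, so $S$ is a polarized bigraded Lefschetz module with differential. By [GN, Théorème 4.5], its cohomology $H_\bullet(S)$ is a polarized bigraded Lefschetz module. In particular $N:H_1(S)\to H_{-1}(S)$ is bijective, and $L$ polarizes $\ker(N|H_0(S))$.

We claim that this kernel is $I_U(X)$. Note that $N:S_1\to S_{-1}$ is bijective and that $S_0=M_U(X^{(0)})\oplus NS_2$, where the first summand is the kernel of $N$.

- If $x\in S_0$ is a cocycle and $Nx=dy$, then $x-dN^{-1}y\in\ker\rho$. So $\ker\rho$ surjects onto $\ker(N|H_0(S))$.
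- Suppose $x\in\ker\rho$ equals $dy$. Then $Ny$ is a cocycle. After changing $y$ by a cocycle, $Ny=d(z_0+Nz')$ with $z_0\in M_U(X^{(0)})$. Hence $x=dN^{-1}dz_0=\pm\rho'\rho z_0$. Conversely, all such elements are boundaries.

This proves the claim, so $L$ polarizes $I_U(X)$.

For general $X$, extend $X\to\mathbb P^N$ to a projective model and take a projective strictly semistable alteration $\pi$ [dJ, 6.5]. If $L$ is ample on it, so is $L+sh$. Finally $\pi_*\pi^*=\deg\pi$, which gives perfectness of the pairing and the vanishing in negative degrees for $X$. ∎

## 4. The perverse filtration and the generic point

### 4.1. The groups $G^c$

Let $A$ be a theory and $P$ a projective space. Let $Z$ be a variety of dimension $n$ with a morphism to $P$, and $h$ the pullback of the hyperplane class. Decompose $A(Z)$ into strings for $h$, that is, into cyclic graded $\mathbb R[h]$-modules. A string running from degree $c-i$ to degree $c+i$ has *centre* $c$.

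The sum $P_c$ of the strings of centre $\le c$ is canonical. An $h$-linear map of degree $2a$ sends $P_c$ into $P_{c+2a}$. Fix $i\ge0$ and put
$$G^c(Z)=\{x\in (P_c/P_{c-1})^{c-i}:h^{i+1}x=0\}.$$
The form $\langle x,h^iy\rangle$ pairs $G^c$ and $G^{2n-c}$ perfectly; we denote it again by $\langle x,y\rangle$. Correspondences over $P$, meaning cycles on $Z\times_PZ'$, act on $G$ with their usual degrees. **The operator $G^c\to G^{c+2}$ induced by $h$ is zero.**

We use the relative hard Lefschetz and Hodge–Riemann theorems for Lefschetz modules of Amini, Huh and Larson [AHL, Theorems 1.7 and 1.9], in the following form:

$$\text{if } L+sh \text{ polarizes } A(Z) \text{ for all rational } s\ge0, \text{ then } L \text{ polarizes } G(Z).\tag{4}$$

The sign on $G^c$ is $\sigma(c-i)$. Their theorems require an open real cone. The Lefschetz determinants are nonzero polynomials in $s$, so $L+sh$ polarizes for all large real $s$, and this provides the cone.

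### 4.2. Passage to the generic fibre

Let $S\subset P$ be a subvariety of dimension $s$, and suppose every component of $Z$ has image $S$. Let $V(Z)\subset G(Z)$ be spanned by the pushforwards from connected varieties $W\to Z$ that do not dominate $S$. Put $\overline G(Z)=G(Z)/V(Z)$.

A relative cycle supported over a closed subset of $S$ lifts to resolutions of the components of the preimage of that subset. So relative correspondences preserve $V$, and those that vanish over the generic point of $S$ take values in $V$. Thus $\overline G$ depends only on the generic fibre, and is functorial for correspondences between generic fibres.

**Proposition 4.1.** *Suppose $A$ is polarized in dimension $\le n=\dim Z$.*

*(i) For $L$ ample, $L^j:\overline G^{n-j}(Z)\to\overline G^{n+j}(Z)$ is injective.*

*(ii) $\overline G^c(Z)=0$ for $c<s$.*

*(iii) $\overline G^s(Z)$ is spanned by pullbacks from the generic fibre of the Stein factorization of $Z\to S$.*

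*Proof.* (i) Assume $j\ge1$. By duality we must show that every $u\in V(Z)^\perp$ of degree $n+j$ lies in $L^jV(Z)^\perp$.

Choose a hypersurface $\Theta\not\supset S$ such that $V(Z)$ is spanned by pushforwards from varieties lying over $\Theta$. Take a log resolution $\pi:Z'\to Z$, an isomorphism outside $\Theta$, on which $\Theta$ pulls back to $\sum n_aE_a$ with $E_a$ smooth and $n_a>0$. Take an ample class $L'=\pi^*L-\sum\tau_aE_a$.

By (4), $\pi^*u=L'^jx$ for some $x$. Since $u$ vanishes on $E_a$, the class $x_a=x|_{E_a}$ is primitive. Since $h$ acts as zero,
$$0=\deg\Theta\cdot\langle x,L'^{j-1}hx\rangle=\sum_an_a\langle x_a,L'^{j-1}x_a\rangle.$$
The forms on the right are definite of the same sign, so all $x_a$ vanish. Hence $u=L^j\pi_*x$. Moreover $\pi_*x\in V(Z)^\perp$, because $\pi^*V(Z)$ consists of sums of pushforwards from the $E_a$.

(ii) The class $L^{n-c}$ vanishes on the generic fibre, which has dimension $n-s$. Apply (i).

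(iii) By a trace argument we may extend the field of constants of the generic fibre. So assume that the fibre is geometrically connected over that field, with structure map $q$ and a rational point $z$. Assume also that $L^{n-s}$ is a combination of rational points $z_a$, and that each pair $z,z_a$ is the image of two rational points of a smooth projective geometrically connected curve $C_a$.

For $b\in\overline G^s(Z)$ put $b'=b-q^*z^*b$. The class of $z$ on $C_a$ kills $b'|_{C_a}$, and it extends to an ample class on a suitable model of $C_a$. By (i), $b'|_{C_a}=0$. Hence $z_a^*b'=0$ for all $a$, so $L^{n-s}b'=0$. By (i) again, $b'=0$. ∎

### 4.3. Polarization without semistable reduction

**Theorem 4.2.** *The theory $I_U$ is polarized.*

*Proof.* Assume this in dimension $<n$. Let $X\subset P$ be connected of dimension $n$. We must show that $h$ polarizes $I_U(X)$. Form $G$ for an arbitrary $i$.

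*First, if $W\to X$ has image of dimension $m<\min(c,n)$, then $G^c(X)\to G^c(W)$ is zero.* Pullback along a modification is injective, so we may take $W$ to be a resolution of its image. By Proposition 4.1(ii), $G^{2m-c}(W)$ is spanned by pushforwards from varieties with smaller image. The assertion follows by duality and induction on $m$.

Now let $x\in G^m(X)$ with $0\le m\le n$. Let $W\to X$ be generically finite onto its image, with $\dim W=m$. By the first assertion, every divisor class kills $x|_W$, so $x|_W$ is primitive. If $m<n$, or if $W$ is the alteration $\widetilde X$ of Proposition 3.2, then (4) gives
$$\sigma(m-i)\langle x|_W,x|_W\rangle\ge0,\quad\text{with equality only if }x|_W=0.\tag{5}$$

Suppose $m<n$. Every $m$-dimensional subvariety $Z\subset X$ is a component of a complete intersection of hypersurfaces in $X$, and $\langle x,h^{n-m}x\rangle=0$. Applying (5) to resolutions of all the components gives $\langle x,[Z]x\rangle=0$.

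Let $W\subset\widetilde X$ be a general intersection of $n-m$ very ample divisors proportional to $L$. By the projection formula and (5), $x|_W=0$. Thus $L^{n-m}x|_{\widetilde X}=0$, and (4) gives $x=0$.

So no string of $I_U(X)$ has centre $<n$. By duality all strings have centre $n$, which is hard Lefschetz for $h$. The space $G^n(X)$ is then the primitive part of $I_U^{n-i}(X)$, and (5) for $W=\widetilde X$ gives the required positivity. ∎

### 4.4. A criterion for purity

**Proposition 4.3.** *Let $X$ be smooth and projective over $K$. Let $Q$ be a direct summand of the Galois representation $H^w(X_{\overline K},\mathbb Q_\ell)$ with $Q^\vee\simeq Q(w)$. Suppose that a correspondence $e$ of degree zero on $X_F$ acts as the identity on $Q$, and as zero on $A^{w+1}(X_F)$ for every polarized theory $A$. Then $Q$ is monodromy-pure of weight $w$.*

*Proof.* Polarized theories over a finite extension of $F$ give polarized theories over $F$ by base change. So we may enlarge $K$ and assume that inertia acts unipotently. By [RZ, dJ], $Q$ is graded by integral Frobenius weights, and $N$ has degree $-2$. Decompose $Q$ into strings for $N$.

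If $Q$ is not monodromy-pure, self-duality gives a string of centre $w-a$ with $a\ge1$. Let $b$ be its length and put $n=a+b-2$. Let $E$ be a Tate curve over $K$. Then $H^1(E_{\overline K})^{\otimes n}$ has a string of length $n+1$ and centre $n$. By the Clebsch–Gordan rule, $Q\otimes H^1(E_{\overline K})^{\otimes n}$ has a string of length $a$ and centre $w+n-a$. Its top element gives a nonzero inertia coinvariant of weight $w+n-1$.

Put $m=w+n+1$ and $\mathfrak m=\mathfrak h(X_F)\otimes\mathfrak h^1(E_F)^{\otimes n}$. The Hochschild–Serre sequence embeds the coinvariants, twisted by $-1$, in $H^m(T\mathfrak m)$. So $e$ fixes a nonzero element of $\mathrm{gr}^W_mH^m(T\mathfrak m)$.

The motive $T\mathfrak m$ descends to a finite field. Its weight spectral sequence therefore degenerates at $E_2$, and identifies this graded piece functorially with $H^0(H^m(tT\mathfrak m))$. By Lemma 2.5, $e$ is nonzero on $I_U^m(\mathfrak m)$ for some $U$.

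On the other hand, $A^c(Z)=I_U^{c+n}(\mathfrak h(Z)\otimes\mathfrak h^1(E_F)^{\otimes n})$ is a polarized theory. This follows from Theorem 4.2 for $Z\times E^n$, because the class of the origin of $E$ kills $\mathfrak h^1(E)$. This contradicts the hypothesis on $e$. ∎

## 5. The key theorem

Let $\overline X$ be smooth and projective over $K$, of pure dimension $d$, with a morphism $g:\overline X\to P=\mathbb P^N$. Put $X=g^{-1}(\mathbb A^N)$, and suppose that $D=\overline X\setminus X$ is a simple normal crossings divisor.

Let a finite abelian group $\Gamma$ act on $\overline X$ over $P$. Let $L$ be an invariant ample class and $\epsilon\in\mathbb Q[\Gamma]$ an idempotent. Suppose that each component of $D$ is fixed pointwise by a subgroup $\Gamma'$ with $\epsilon\sum_{\gamma\in\Gamma'}\gamma=0$.

**Theorem 5.1.** *Assume one of the following.*

*(a) $\dim(X\times_PX)\le d+1$.*

*(b) There is $\Lambda\in CH_{d+1}(X\times_PX)$, commuting with $\epsilon$, such that $\epsilon L,\epsilon[L,\Lambda],\epsilon\Lambda$ satisfy the relations of $\mathfrak{sl}_2$.*

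*Then $\epsilon H_c^w(X_{\overline K},\mathbb Q_\ell)$ is monodromy-pure of weight $w$ for every $w$.*

*Proof.* The $\epsilon$-part of the direct image of the constant sheaf under $D\to D/\Gamma$ has zero stalks. So $\epsilon H^w_c(X_{\overline K})=\epsilon H^w$, where $H^w=H^w(\overline X_{\overline K})$. The correspondence $\epsilon$ is its own transpose and commutes with $L$. By hard Lefschetz and duality, $\epsilon H^w$ is self-dual and we may assume $w\ge d$.

We construct a correspondence $e$ as in Proposition 4.3. From now on we work over $F$, and $A$ is any polarized theory.

The idempotent $\epsilon$ kills pushforward from each component of $D$. Hence it kills every relative correspondence supported at infinity, and in particular $\epsilon h=0$. Taking $i=0$ in §4.1, we get
$$\epsilon A^c(\overline X)=\epsilon G^c(\overline X).$$

*Case (b).* The closure of $\Lambda$ makes $\epsilon A(\overline X)$ and $\epsilon H^\bullet$ into $\mathfrak{sl}_2$-modules. On each of them, the operator $\theta=[L,\epsilon\Lambda\epsilon]$ preserves degrees. The grading by eigenvalues of $\theta$ and the grading by degree minus $d$ both split the monodromy filtration of $L$. Since they commute, they coincide. So $e=\epsilon(w+1-d-\theta)$ works.

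*Case (a).* Fix $j\ge1$. Let $\Phi_s\subset G^{d-j}(\overline X)$ be spanned by the pushforwards from varieties that map into $D$, or whose image in $P$ has dimension $\le s$. Relative correspondences of degree zero preserve this filtration. Also $\Phi_d=G^{d-j}(\overline X)$ and $\epsilon\Phi_{-1}=0$.

The quotient $\Phi_s/\Phi_{s-1}$ is spanned by the images of the groups $\overline G^c(\widetilde Z)$. Here $\widetilde Z$ resolves a subvariety $Z\not\subset D$ with $\dim g(Z)=s$, and $c=2\dim Z-d-j$. Hypothesis (a) gives $2\dim Z-s\le d+1$, hence
$$c\le s+1-j.$$

If $j\ge2$, all these groups vanish by Proposition 4.1(ii). So $\epsilon A^{d-j}(\overline X)=0$, and dually $\epsilon A^{d+j}(\overline X)=0$. For $w>d$ we can therefore take $e=\epsilon$.

It remains to treat $w=d$, for which we take $j=1$. Only subvarieties with $2\dim Z=d+1+s$ contribute. There are finitely many, since each is the projection of a component of $X\times_PX$ of dimension $d+1$. We adapt the construction of projectors for semismall maps in [dCM].

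For each image $S=g(Z)$, let $B_S$ be the disjoint union of smooth projective models of the Stein factorizations of those $\widetilde Z\to S$. The varieties $\widetilde Z$ define a relative correspondence $\gamma_S:G^s(B_S)\to G^{d-1}(\overline X)$. By Proposition 4.1(iii),
$$\Phi_s=\Phi_{s-1}+\sum_{\dim S=s}\operatorname{im}\gamma_S.\tag{6}$$

We claim that ${}^t\gamma_SL\gamma_S$ is invertible over the generic point of $S$. Let $X_{\bar\eta}$ be the fibre over a geometric generic point of $S$; it has dimension $r=(d+1-s)/2$. Over $\bar\eta$ the correspondence is a matrix indexed by the $r$-dimensional components of $X_{\bar\eta}$. It is the matrix of the refined intersection map
$$L:H_{2r}(X_{\bar\eta})\to H^{2r}(X_{\bar\eta}).$$
By (a), $Rg_*\mathbb Q_\ell[d]$ has perverse degrees in $[-1,1]$ on $\mathbb A^N$. By the decomposition theorem and the support conditions, the target is the generic stalk of the summand of ${}^p\mathcal H^1$ with strict support $S$. Dually, the source is the corresponding stalk for ${}^p\mathcal H^{-1}$. Relative hard Lefschetz in characteristic zero [BBD, 6.2.10] proves the claim.

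Choose a relative correspondence $\mu_S$ on $B_S$ that is generically inverse to ${}^t\gamma_SL\gamma_S$, and put
$$\Lambda_s=\sum_{\dim S=s}\gamma_S\,\mu_S\,{}^t\gamma_S.$$
Then $(1-\Lambda_sL)\gamma_S$ is supported over a subset of dimension $<s$. By (6), $1-\Lambda_sL$ sends $\Phi_s$ into $\Phi_{s-1}$. Consequently
$$e'=\epsilon(1-\Lambda_0L)\epsilon(1-\Lambda_1L)\epsilon\cdots(1-\Lambda_dL)\epsilon$$
kills $A^{d-1}(\overline X)$, and $e={}^te'$ kills $A^{d+1}(\overline X)$. This correspondence does not depend on $A$.

Finally, $\epsilon H^{d-2}=\epsilon H_c^{d-2}(X_{\overline K})=0$ by Artin vanishing on $\mathbb A^N$. On $H^d$, each operator $\epsilon L\,{}^t\Lambda_s\epsilon$ factors through this group. So $e$ is the identity on $\epsilon H^d$. ∎

## 6. Proof of the main theorem

### 6.1. Hypotheses and notation

Put $\mathcal F={}^p\mathcal H^j(Rf_*\overline{\mathbb Q}_\ell[d])$ and $w=d+j$. By relative hard Lefschetz, $\mathcal F[-j]$ is a direct summand of $Rf_*\overline{\mathbb Q}_\ell[d]$ over $K$.

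Nearby cycles of constant sheaves are mixed [HZ, §1.2]. Extending $f$ to a projective morphism over $\mathcal Y$, we see that $\Psi\mathcal F$ is mixed. Let $W$ be its weight filtration. We must show that the maps
$$N^a:\mathrm{gr}^W_{w+a}\Psi\mathcal F\to\mathrm{gr}^W_{w-a}\Psi\mathcal F(-a)\tag{7}$$
are isomorphisms for all $a\geq 0$.

This is local on $\mathcal Y$ and unaffected by finite extensions of $K$, which we make freely. After translating affine coordinates and shrinking $\mathcal Y$, we may assume that $\mathcal Y$ is closed in $C^m$, where $C=\mathbb A^1_{\mathcal O}\setminus\{0,1\}$. Embed $C^m$ as a closed subscheme of $\mathbb A^N$.

Choose a smooth projective compactification $\overline X\to\mathbb P^N$ of $X$ with simple normal crossings boundary $D$. In case (b), choose it so that $L$ extends to an ample class. Put $u_i=x_i(1-x_i)$. Since $X\to C_K^m$ is proper, along each component of $D$ some $u_i$ has nonzero order.

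### 6.2. Choice of a Kummer sheaf

Let $n_1,\dots,n_m$ be distinct odd primes different from $p$. Let $\mathcal L_i$ be the rank one sheaf on $C^m$ defined by $u_i^{1/n_i}$ and a nontrivial character of $\mu_{n_i}$. Put $\mathcal L=\bigotimes\mathcal L_i$. The following is a form of generic vanishing; compare [GL].

**Lemma 6.1.** *Fix finitely many nonzero perverse sheaves $\mathcal P$ on $C_k^m$. If $n_m,\dots,n_1$ are chosen in turn, each large enough, then*
$$R\Gamma_c(C_k^m,\mathcal P\otimes\mathcal L)\xrightarrow{\ \sim\ } R\Gamma(C_k^m,\mathcal P\otimes\mathcal L),$$
*and this complex is nonzero and concentrated in degree $0$.*

*Proof.* Compactify the last factor $C$ to $\mathbb P^1$. Along each of the three boundary sections, the tame nearby cycles of $\mathcal P$ have finitely many monodromy eigenvalues. For large $n_m$, those of $\mathcal P\otimes\mathcal L_m$ therefore do not have the eigenvalue $1$.

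So the direct images of $\mathcal P\otimes\mathcal L_m$ on $C_k^{m-1}$, with and without compact supports, agree. They are perverse by Artin vanishing. They are nonzero: over a generic point of the image of the support, $\mathcal P$ restricts up to shift to a nonzero perverse sheaf on $C$, and such a sheaf has positive Euler characteristic by the Grothendieck–Ogg–Shafarevich formula. We conclude by induction on $m$. ∎

Apply the lemma to the geometric constituents of $\Psi\mathcal F$. Take each $n_i$ also larger than the absolute values of the orders of $u_i$ along $D$. The functor
$$\Omega(\mathcal P)=H_c^0(\mathcal Y_k,\mathcal P\otimes\mathcal L)$$
is exact and faithful on the Serre subcategory generated by these constituents. It preserves purity and weights, by the upper bound for $H_c^0$ and the lower bound for $H^0$ [D].

### 6.3. Purity of the twisted cohomology

**Proposition 6.2.** *$H_c^w(X_{\overline K},f^*\mathcal L)$ is monodromy-pure of weight $w$.*

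*Proof.* Put $n=\prod n_i$, and let $X_1\to X$ be the $\mu_n$-torsor defined by the $u_i^{1/n_i}$. Kawamata's covering theorem [KMM, 1-1-1] gives a finite abelian Galois cover $X'\to\overline X$, with group $\Gamma_1$, such that $X'$ is smooth and $D$ pulls back to $n$ times a simple normal crossings divisor.

The pullback of $X_1$ extends to an étale $\mu_n$-torsor $\widehat X\to X'$. The group $\Gamma=\Gamma_1\times\mu_n$ acts on $\widehat X$ with quotient $\overline X$. Let $\epsilon\in\mathbb Q[\Gamma]$ project onto the characters that are trivial on $\Gamma_1$ and faithful on $\mu_n$.

By the choice of the $n_i$, the inertia group of each boundary component of $\widehat X$ has nontrivial image in $\mu_n$. So $\widehat X\to\mathbb P^N$ satisfies the standing assumptions of §5.

Hypothesis (a) passes to finite covers. In case (b), $\Lambda$ induces a $\mu_n$-invariant cycle $\Lambda_1$ on $X_1$ by base change. If $\pi$ is the quotient map by $\Gamma_1$ over $X_1$, then $|\Gamma_1|^{-1}\pi^*\Lambda_1\pi_*$ satisfies (b) of Theorem 5.1.

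The group in the statement is a direct summand of the one given by Theorem 5.1, with scalars extended to $\overline{\mathbb Q}_\ell$. ∎

### 6.4. End of the proof

*Proof of Theorem 1.2.* Since $\mathcal L$ is lisse on $\mathcal Y$, we have $\Psi(\mathcal F\otimes\mathcal L)=\Psi\mathcal F\otimes\mathcal L$. There are natural Galois-equivariant maps
$$H_c^0(\mathcal Y_k,\Psi\mathcal F\otimes\mathcal L)\to H_c^0(Y_{\overline K},\mathcal F\otimes\mathcal L)\to H^0(Y_{\overline K},\mathcal F\otimes\mathcal L)\to H^0(\mathcal Y_k,\Psi\mathcal F\otimes\mathcal L).$$
Their composite forgets supports, so it is an isomorphism by Lemma 6.1. Hence $\Omega(\Psi\mathcal F)$ is a direct summand of the second group, and therefore of $H_c^w(X_{\overline K},f^*\mathcal L)$.

By Proposition 6.2 it is monodromy-pure of weight $w$. Thus $\Omega$ sends (7) to an isomorphism. As $\Omega$ is exact and faithful, (7) is an isomorphism. ∎

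*Proof of Corollary 1.3.* Monodromy-purity passes to direct summands.

For (1), let $X\to Y$ be a projective resolution. Then $\mathrm{IC}_Y$ is a summand of ${}^p\mathcal H^0(Rf_*\overline{\mathbb Q}_\ell[d])$. A semismall resolution satisfies (a). In general, a component of $X\times_YX$ with image $S\neq Y$ has dimension at most $2(d-1)-\dim S$. This exceeds $d+1$ only if $S$ has codimension at least $4$. So (a) holds after removing the closures of these $S$ from $\mathcal Y$.

Case (2) satisfies (a). For (3), every power of the abelian scheme satisfies (b), by Künnemann's Lefschetz decomposition [K1]. ∎

We end with the local invariant cycle theorem for these morphisms.

**Proposition 6.3.** *Let $\mathcal X$ be regular and flat over $\mathcal O$, and let $f:\mathcal X\to\mathcal Y$ be projective, with generic fibre as in Theorem 1.2. Let $I$ be the inertia group. Then for every $j$ the map*
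$${}^p\mathcal H^j(Rf_{k*}\overline{\mathbb Q}_\ell[d])\longrightarrow{}^p\mathcal H^j(Rf_{k*}\Psi\overline{\mathbb Q}_\ell[d])^I$$
*is surjective.*

*Proof.* Work over the strict henselization of $\mathcal O$. Let $\iota$ and $\kappa$ be the inclusions of the special and generic fibres of $\mathcal X$. The target is a quotient of ${}^p\mathcal H^j(Rf_{k*}\iota^*R\kappa_*\overline{\mathbb Q}_\ell[d])$. By localization, the cokernel of our map is therefore a subquotient of ${}^p\mathcal H^{j+1}(Rf_{k*}\iota^!\overline{\mathbb Q}_\ell[d])$.

By absolute purity, $\iota^!\overline{\mathbb Q}_\ell(d+1)[2d+2]$ is the dualizing complex of $\mathcal X_k$. So the cokernel has weights $\ge d+j+1$. But the target lies in $\ker N$, which has weights $\le d+j$ by Theorem 1.2. Hence the cokernel is zero. ∎

## References

[AHL] O. Amini, J. Huh, M. Larson, *A decomposition theorem for Lefschetz modules*, arXiv:2511.02026.

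[An] Y. André, *Pour une théorie inconditionnelle des motifs*, Publ. Math. IHÉS 83 (1996).

[Ao] K. Aoki, *The weight complex functor is symmetric monoidal*, Adv. Math. 368 (2020).

[BB] A. Beilinson, J. Bernstein, *A proof of Jantzen conjectures*, Adv. Soviet Math. 16 (1993).

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[BG] S. Bloch, D. Gieseker, *The positivity of the Chern classes of an ample vector bundle*, Invent. Math. 12 (1971).

[BGS] S. Bloch, H. Gillet, C. Soulé, *Algebraic cycles on degenerate fibers*, in Arithmetic Geometry (Cortona, 1994), Cambridge, 1997.

[Bo] P. Boyer, *Monodromie du faisceau pervers des cycles évanescents de quelques variétés de Shimura simples*, Invent. Math. 177 (2009).

[Bon] M. Bondarko, *Weight structures vs. t-structures; weight filtrations, spectral sequences, and complexes*, J. K-Theory 6 (2010).

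[CD1] D.-C. Cisinski, F. Déglise, *Triangulated Categories of Mixed Motives*, Springer, 2019.

[CD2] D.-C. Cisinski, F. Déglise, *Étale motives*, Compos. Math. 152 (2016).

[dCM] M. de Cataldo, L. Migliorini, *The Chow motive of semismall resolutions*, Math. Res. Lett. 11 (2004).

[D] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).

[F] L. Fargues, *Filtration de monodromie et cycles évanescents formels*, Invent. Math. 177 (2009).

[GL] O. Gabber, F. Loeser, *Faisceaux pervers ℓ-adiques sur un tore*, Duke Math. J. 83 (1996).

[GN] F. Guillén, V. Navarro Aznar, *Sur le théorème local des cycles invariants*, Duke Math. J. 61 (1990).

[HZ] D. Hansen, B. Zavyalov, *Arithmetic properties of ℓ-adic étale cohomology and nearby cycles of rigid analytic spaces*, arXiv:2301.01800.

[KM] N. Katz, W. Messing, *Some consequences of the Riemann hypothesis for varieties over finite fields*, Invent. Math. 23 (1974).

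[KMM] Y. Kawamata, K. Matsuda, K. Matsuki, *Introduction to the minimal model problem*, Adv. Stud. Pure Math. 10 (1987).

[K1] K. Künnemann, *A Lefschetz decomposition for Chow motives of abelian schemes*, Invent. Math. 113 (1993).

[K2] K. Künnemann, *The Kähler identity for bigraded Hodge–Lefschetz modules and its application in non-archimedean Arakelov geometry*, J. Algebraic Geom. 7 (1998).

[RZ] M. Rapoport, T. Zink, *Über die lokale Zetafunktion von Shimuravarietäten*, Invent. Math. 68 (1982).

[Sa] M. Saito, *Monodromy filtration and positivity*, arXiv:math/0006162.

[Sc] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012).
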